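\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\mult}{mult}

\title{Rational curves govern effective birationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, on a complex Fano variety with arbitrary singularities, the least $m$ for which $|-mK_X|$ is birational is the reciprocal of the least anticanonical degree of a rational curve through a very general point, up to a factor bounded in terms of the dimension. The same argument extends Khinchin's flatness theorem to log Calabi--Yau pairs.
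\end{abstract}

\maketitle

\section{Introduction}

Effective birationality is the starting point of most boundedness results in birational geometry. For an $\epsilon$-lc weak Fano variety $X$ of dimension $n$, Birkar showed that $|-mK_X|$ defines a birational map for some $m$ depending only on $n$ and $\epsilon$ \cite[Theorem 1.2]{Bir19}. There is no such bound for klt Fano varieties. Indeed, for pairwise coprime weights, the anticanonical volume $(a+b+c)^2/abc$ of $\bP(a,b,c)$ can be arbitrarily small.

One obstruction is easy to see. For a nef and big divisor $N$, let $\ell(N)$ be the infimum of the $N$-degrees of rational curves through a very general point (see Definition \ref{df:ell}). If $|mN|$ is birational, then $m\ge 1/\ell(N)$. We ask whether this obstruction accounts for everything that Birkar's theorem leaves open.

\begin{question}\label{qs:main}
Let $X$ be a klt Fano variety of dimension $n$. Is $|-mK_X|$ birational as soon as $m\cdot\ell(-K_X)$ exceeds a constant depending only on $n$?
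\end{question}

We have not seen the question stated in this form, but two cases of it are known. For $\epsilon$-lc varieties, with a constant depending also on $\epsilon$, it follows from Birkar's work. For toric varieties, $\ell(N)$ is the lattice width of the polytope of $N$, and the answer comes from Khinchin's flatness theorem \cite{Khi}. Ambro and Ito \cite{AI} compared this width with the Seshadri constant at a very general point, as part of an algebro-geometric counterpart of the geometry of numbers. The role of rational curves in computing anticanonical Seshadri constants of del Pezzo surfaces was studied by Broustet \cite{Bro}.

Outside the Fano case, the general results also restrict the singularities. Hacon, McKernan and Xu \cite[Theorem 1.3]{HMX} treat lc pairs of general type with coefficients in a DCC set. Birkar \cite[Theorem 1.1]{Bir23} treats nef and big divisors on $\epsilon$-lc varieties.

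We answer Question \ref{qs:main} affirmatively by proving the following theorem, in which \emph{nothing} is assumed about the singularities of the pair.

\begin{theorem}\label{th:main}
For each positive integer $n$ and each $\delta>0$ there is a positive integer $c=c(n,\delta)$ with the following property. Let $(X,\Delta)$ be a projective pair of dimension $n$, and let $N$ be a nef and big $\bR$-Cartier $\bR$-divisor on $X$. Assume that
\begin{enumerate}
\item[(a)] $N-(K_X+\Delta)$ is pseudo-effective, and
\item[(b)] every prime divisor whose coefficient in $N$ is not an integer has coefficient at least $\delta$ in $\Delta$.
\end{enumerate}
Then $|\lfloor mN\rfloor|$ defines a birational map for every integer
\[
m\ \ge\ c\cdot\max\{1,\,1/\ell(N)\}.
\]
\end{theorem}

Together with the obstruction above, this determines the least such $m$ up to a bounded factor. If $X$ is not uniruled, then $\ell(N)=\infty$ and the bound depends only on $n$ and $\delta$. If the nonzero coefficients of $\Delta$ are at least $\delta$, then (a) and (b) hold for $N=K_X+\Delta$ or $N=-(K_X+\Delta)$ whenever that divisor is nef and big.

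We single out two consequences. Write $\varepsilon(N)$ for the Seshadri constant of $N$ at a very general point.

\begin{corollary}\label{cr:fano}
There is a constant $C=C(n)$ with the following property. Let $X$ be a normal projective variety of dimension $n$ such that $-K_X$ is $\bQ$-Cartier, nef and big. Then $|-mK_X|$ is birational for every integer $m\ge C/\ell(-K_X)$. The least positive integer $m(X)$ for which it is birational satisfies
\[
\frac1{\ell(-K_X)}\ \le\ \frac1{\varepsilon(-K_X)}\ \le\ m(X)\ \le\ \frac{C}{\ell(-K_X)}.
\]
In particular, $\ell(-K_X)\le C\cdot\big((-K_X)^n\big)^{1/n}$.
\end{corollary}

For varieties of small volume, the last inequality improves the bound $\ell(-K_X)\le 2n$ of Miyaoka and Mori \cite{MM}.

\begin{corollary}\label{cr:flat}
Let $(X,B)$ be a projective pair of dimension $n$ such that $K_X+B\equiv0$ and the nonzero coefficients of $B$ are at least $\delta$. Let $N$ be a nef and big $\bR$-Cartier $\bR$-divisor supported on $\Supp B$. Then, with $c=c(n,\delta)$,
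\[
\ell(N)/c\ \le\ \varepsilon(N)\ \le\ \ell(N).
\]
Moreover, if $\ell(N)\ge c$, then $|\lfloor N\rfloor|$ defines a birational map.
\end{corollary}

The proof of Theorem \ref{th:main} is a reduction to \cite[Theorem 1.1]{Bir23}, which is its one deep boundedness input. We first replace $X$ by a $\frac12$-lc model $Y$ on which every exceptional divisor has coefficient at least $\frac12$ in the crepant boundary $\Gamma$ (Proposition \ref{pr:model}). Birkar's theorem does not yet apply, since the pullback of $N$ has uncontrolled fractional coefficients. However, they occur only along components of $\Gamma$ whose coefficients are bounded below. By bend and break, $\Gamma$ is dominated by $(1+2n/\ell(N))N$ (see Proposition \ref{pr:psef} and \eqref{eq:dominate}). This leaves enough room to round down a multiple of $N$ of the expected size.

The constants we obtain are not explicit. In the last section we give an application to families with a dense set of Fano type fibers, and say what remains open there.

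\section{Preliminaries}

We work over $\bC$, and follow \cite{KM} for the terminology of the minimal model program. A \emph{pair} $(X,\Delta)$ consists of a normal variety $X$ and an effective $\bR$-divisor $\Delta$ such that $K_X+\Delta$ is $\bR$-Cartier. It is \emph{$\epsilon$-lc} if every prime divisor over $X$ has log discrepancy at least $\epsilon$.

For an $\bR$-divisor $D$ on a normal projective variety $X$, put
\[
H^0(X,D)=\{g\in\bC(X)^*\mid \divi g+D\ge0\}\cup\{0\}.
\]
We call $D$ \emph{birational} if this space is nonzero and the ratios of its nonzero elements generate $\bC(X)$. This means that $|\lfloor D\rfloor|$ defines a birational map. A sum of birational divisors is birational. If $D$ is $\bR$-Cartier and $\pi\colon Y\to X$ is a birational morphism of normal projective varieties, then $H^0(Y,\pi^*D)=H^0(X,D)$.

\begin{definition}\label{df:ell}
Let $N$ be a nef $\bR$-Cartier divisor on a normal projective variety $X$. Call a subset of $X$ \emph{meagre} if it lies in a countable union of proper Zariski closed subsets.
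\begin{enumerate}
\item $\ell(N)$ is the infimum of the numbers $d$ such that the union of the irreducible rational curves $C\subset X$ with $N\cdot C\le d$ is not meagre. If there is no such $d$, we set $\ell(N)=\infty$ and $1/\ell(N)=0$.
\item $\varepsilon(N)$ is the supremum of the numbers $e$ such that, for every $x$ outside a meagre subset, all irreducible curves $C$ through $x$ satisfy $N\cdot C\ge e\mult_xC$.
\end{enumerate}
\end{definition}

Both invariants are homogeneous of degree one in $N$. The elementary half of our estimates is contained in the next lemma.

\begin{lemma}\label{lm:easy}
Let $N$ be nef and big, and let $n=\dim X$. Then $\varepsilon(N)\le\ell(N)$ and $\varepsilon(N)^n\le N^n$. If $mN$ is birational, then $\varepsilon(N)\ge1/m$. In particular, $\ell(N)>0$.
\end{lemma}

\begin{proof}
The first inequality follows from the definitions. For the second, take $0\le e<\varepsilon(N)$ and blow up a very general point, with exceptional divisor $G$. The pullback of $N$ minus $eG$ is nef, so its top self-intersection $N^n-e^n$ is nonnegative.

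Suppose that $mN$ is birational. Choose a resolution $\mu\colon W\to X$ such that $m\mu^*N=M+F$, where $F\ge0$ and $M$ is a base point free divisor defining a birational morphism $\varphi$ onto its image. Let $x\in W\setminus\Supp F$ be a point near which $\mu$ and $\varphi$ are isomorphisms. Given an irreducible curve $C$ through $x$, take a hyperplane through $\varphi(x)$ that does not contain $\varphi(C)$. Its pullback shows that
\[
m\,\mu^*N\cdot C\ \ge\ M\cdot C\ \ge\ \mult_xC .
\]
Hence $\varepsilon(N)\ge1/m$. The last assertion holds because a big divisor has a birational multiple.
\end{proof}

We shall use the following two theorems.

\begin{theorem}[{\cite[Theorem 1.1]{Bir23}}]\label{th:birkar}
For each positive integer $n$ and all $\epsilon,\gamma>0$ there is a positive integer $b=b(n,\epsilon,\gamma)$ with the following property. Let $Y$ be a projective $\epsilon$-lc variety of dimension $n$, and let $L$ be a nef and big $\bR$-divisor on $Y$. Assume that
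\begin{enumerate}
\item $L-K_Y$ is pseudo-effective, and
\item $L=E+R$, where $E$ is integral and pseudo-effective, and $R\ge0$ has all its nonzero coefficients at least $\gamma$.
\end{enumerate}
Then $qL$ is birational for every integer $q\ge b$.
\end{theorem}

\begin{theorem}[{\cite{MM}, \cite[Theorem II.5.8]{Kol}}]\label{th:mm}
Let $W$ be a projective variety of dimension $n$ and $M$ a nef $\bR$-Cartier divisor on it. Let $Z$ be an irreducible curve in the smooth locus of $W$ with $K_W\cdot Z<0$. Then through every point of $Z$ there is a rational curve $C$ with
\[
M\cdot C\ \le\ 2n\,\frac{M\cdot Z}{-K_W\cdot Z}.
\]
\end{theorem}

Rational curves enter the proof through the following standard consequence of bend and break.

\begin{proposition}\label{pr:psef}
Let $N$ be a nef and big $\bR$-Cartier divisor on a normal projective variety $X$ of dimension $n$. Let $\pi\colon Y\to X$ be a birational morphism from a normal $\bQ$-factorial projective variety. Then
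\[
K_Y+\frac{2n}{\ell(N)}\,\pi^*N
\]
is pseudo-effective.
\end{proposition}

\begin{proof}
Pseudo-effectivity is preserved by birational pushforward, so we may assume that $Y$ is smooth. It is also a closed condition, so it is enough to treat $K_Y+a\pi^*N$ for each $a>2n/\ell(N)$.

Suppose that this divisor is not pseudo-effective. By \cite[Theorem 0.2]{BDPP}, it has negative degree on the general member $Z$ of a family of irreducible curves covering $Y$. Thus
\[
-K_Y\cdot Z>a\,\pi^*N\cdot Z\ge0.
\]
By Theorem \ref{th:mm}, a general point of $Y$ lies on a rational curve $C$ with $\pi^*N\cdot C\le 2n/a$. Such a curve maps birationally onto its image in $X$. Therefore $\ell(N)\le 2n/a$, contrary to the choice of $a$.
\end{proof}

Next we construct the model to which Theorem \ref{th:birkar} will be applied. A resolution would not do, because its crepant boundary can have negative coefficients. On a terminalization the coefficients are nonnegative, but they can be arbitrarily small.

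\begin{proposition}\label{pr:model}
Let $(X,\Delta)$ be a projective pair. There is a projective birational morphism $\pi\colon Y\to X$ such that
\begin{enumerate}
\item $Y$ is $\bQ$-factorial and $\frac12$-lc, and
\item the divisor $\Gamma$ defined by $K_Y+\Gamma=\pi^*(K_X+\Delta)$ is effective, and every $\pi$-exceptional prime divisor has coefficient at least $\frac12$ in $\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a projective resolution $W\to X$ whose reduced exceptional divisor $F$ has simple normal crossings. The pair $(W,\frac12F)$ is $\frac12$-lc by \cite[Corollary 2.31]{KM}.

Every divisor on $W$ is big over $X$. Hence, by \cite{BCHM}, a $(K_W+\frac12F)$-MMP over $X$ with scaling of an ample divisor ends with a $\bQ$-factorial minimal model $\pi\colon Y\to X$. The pushforward $F_Y$ of $F$ is the reduced exceptional divisor of $\pi$. Log discrepancies do not decrease along the MMP \cite[Lemma 3.38]{KM}. So $(Y,\frac12F_Y)$ is $\frac12$-lc, and therefore so is $Y$.

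The divisor $D=\Gamma-\frac12F_Y$ satisfies
\[
-D=K_Y+\tfrac12F_Y-\pi^*(K_X+\Delta),
\]
which is nef over $X$. Moreover $\pi_*D=\Delta\ge0$. The negativity lemma \cite[Lemma 3.39]{KM} gives $D\ge0$, which is (2).
\end{proof}

\section{Proof of Theorem \ref{th:main}}

\begin{proof}[Proof of Theorem \ref{th:main}]
Decreasing $\delta$, we may assume that $\delta\le\frac12$. Let $\pi\colon Y\to X$ and $\Gamma$ be as in Proposition \ref{pr:model}. Put
\[
N_Y=\pi^*N,\qquad a=\frac{2n}{\ell(N)} .
\]
The number $a$ is finite by Lemma \ref{lm:easy}. By (a) and Proposition \ref{pr:psef}, the divisor
\begin{equation}\label{eq:dominate}
(1+a)N_Y-\Gamma=(N_Y-K_Y-\Gamma)+(K_Y+aN_Y)
\end{equation}
is pseudo-effective.

Let $S$ be the sum of the prime divisors on $Y$ whose coefficient in $\Gamma$ is at least $\delta$. Since $\Gamma$ is effective, $\delta S\le\Gamma$. Every $\pi$-exceptional prime divisor is a component of $S$. By (b), it follows that $N_Y$ has integer coefficients outside $S$.

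Set $t_0=\lceil 2(1+a)/\delta\rceil$, and let $t\ge t_0$ be an integer. Write $tN_Y=E+R$, where
\[
E=\lfloor tN_Y\rfloor-S,\qquad R=\{tN_Y\}+S .
\]
We check the hypotheses of Theorem \ref{th:birkar} for the nef and big divisor $L=tN_Y$.

The divisor $R$ is supported on $S$, and its coefficients along $S$ lie in $[1,2)$. In particular,
\[
0\le R\le 2S\le\frac2\delta\,\Gamma .
\]
The divisor $E$ is integral, and
\[
E=\frac2\delta\big((1+a)N_Y-\Gamma\big)
+\Big(t-\frac{2(1+a)}{\delta}\Big)N_Y
+\Big(\frac2\delta\,\Gamma-R\Big).
\]
The first summand is pseudo-effective by \eqref{eq:dominate}, the second is nef, and the third is effective. Hence $E$ is pseudo-effective. Finally,
\[
tN_Y-K_Y=(t-1)N_Y+(N_Y-K_Y-\Gamma)+\Gamma
\]
is pseudo-effective by (a).

Put $b=b(n,\frac12,1)$. Theorem \ref{th:birkar} now shows that
\begin{equation}\label{eq:products}
qtN\ \text{ is birational for all integers } q\ge b \text{ and } t\ge t_0 .
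\end{equation}

It remains to pass from these products to all large integers. Every integer at least $b^2$ is a nonnegative integral combination of $b$ and $b+1$. Consequently, every integer
\[
m\ge(2b+1)t_0+b^2
\]
can be written as $m=bt+(b+1)t'$ with integers $t,t'\ge t_0$. By \eqref{eq:products}, the divisor $mN$ is then a sum of two birational divisors, so it is birational. Since
\[
t_0\le\Big(1+\frac{4n+2}{\delta}\Big)\max\{1,\,1/\ell(N)\},
\]
we may take $c=(2b+1)\big\lceil 1+(4n+2)/\delta\big\rceil+b^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:fano}]
Write $\ell=\ell(-K_X)$. A general complete intersection curve $Z$ of very ample divisors lies in the smooth locus of $X$. It satisfies $-K_X\cdot Z>0$, because $-K_X$ is big. Theorem \ref{th:mm} with $M=-K_X$ gives $\ell\le2n$. Therefore $\max\{1,1/\ell\}\le 2n/\ell$.

Apply Theorem \ref{th:main} with $\Delta=0$, $N=-K_X$ and $c=c(n,1)$. It shows that $-mK_X$ is birational for every integer $m\ge 2nc/\ell$. Hence
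\[
m(X)\le \frac{2nc}{\ell}+1\le\frac{2n(c+1)}{\ell},
\]
and we take $C=2n(c+1)$. The remaining inequalities follow from Lemma \ref{lm:easy}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:flat}]
Every positive real multiple of $N$ satisfies (a) and (b) with $\Delta=B$. Let $r$ be a real number with $0<r\le\ell(N)$. Then $\ell(N/r)\ge1$, so $(c/r)N$ is birational by Theorem \ref{th:main}. Lemma \ref{lm:easy} gives $\varepsilon(N)\ge r/c$. As $r$ is arbitrary and $\varepsilon(N)$ is finite, $\ell(N)$ is finite and the stated inequalities hold. If $\ell(N)\ge c$, the choice $r=c$ shows that $N$ is birational.
\end{proof}

\begin{remark}
Let $X$ be a projective toric variety with its toric boundary $B$. Let $N$ correspond to a real polytope $\Pi$, with support function $h$. A rational curve that meets the torus has contact vectors $v_1,\dots,v_k$ along the boundary. These are nonzero lattice vectors with sum zero, and the degree of the curve is
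\[
\sum_i h(v_i)\ \ge\ h(v_1)+h(-v_1).
\]
Translates of one-parameter subgroups give equality, so $\ell(N)$ is the lattice width of $\Pi$. Corollary \ref{cr:flat} therefore says that a polytope of width at least $c(n,1)$ contains lattice points whose differences generate the lattice. This is a form of Khinchin's flatness theorem.
\end{remark}

\section{Concluding discussion: toward families and arbitrary polarizations}

Recall that a normal projective variety $X$ is \emph{of Fano type} if there is a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample. By \cite{BCHM}, such a variety has an anticanonical model $X^{\mathrm{ac}}$. This is a klt Fano variety with
\[
H^0(X^{\mathrm{ac}},-mK_{X^{\mathrm{ac}}})=H^0(X,-mK_X)\quad\text{for all } m\ge0 .
\]

Choi, Li and Zhou ask whether a family with a Zariski dense set of Fano type fibers is generically of Fano type \cite[Question 1.1]{CLZ}. They prove this for weak Fano fibers, for very general fibers, and for fibers with bounded klt complements. Kim \cite{Kim} proves it for surfaces and for fibers of constant anticanonical volume. One difficulty is that the singularities of the anticanonical models are not known to be bounded. Corollary \ref{cr:fano} needs no such bound, and it gives the following criterion.

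\begin{proposition}\label{pr:family}
Let $f\colon\mathcal X\to T$ be a projective surjective morphism of varieties. Suppose that the fibers $X_s$ over a Zariski dense set $\Sigma$ of closed points are of Fano type. Then the following are equivalent.
\begin{enumerate}
\item The anticanonical divisor of the geometric generic fiber is big.
\item The numbers $\ell(-K_{X_s^{\mathrm{ac}}})$ are bounded away from zero on a subset of $\Sigma$ that is Zariski dense in $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
After shrinking, we may assume that $T$ is smooth and that $f$ is flat with normal, geometrically integral fibers of dimension $n$. For each $m$ there is a nonempty affine open set $T_m\subset T$ such that every section of $-mK_{X_s}$, for $s\in T_m$, lifts to a section of $-mK_{\mathcal X/T}$ over $T_m$. This follows from generic flatness and cohomology and base change, as in the proof of \cite[Theorem 1.2]{CLZ}.

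Assume (2). By Corollary \ref{cr:fano}, there is a single $m$ such that $-mK_{X_s}$ is birational for a dense set of points $s$. Choose one of them in $T_m$. Take sections $\sigma_0,\dots,\sigma_n$ of $-mK_{X_s}$ with
\[
d(\sigma_1/\sigma_0)\wedge\dots\wedge d(\sigma_n/\sigma_0)\ne0,
\]
and lift them over $T_m$. The corresponding relative form is nonzero on the generic fiber, which proves (1).

Assume (1). Then $|-mK|$ is birational on the geometric generic fiber for some $m$, and hence on every fiber over a nonempty open set. Over that set, Lemma \ref{lm:easy} gives $\ell(-K_{X_s^{\mathrm{ac}}})\ge1/m$.
\end{proof}

This does not settle the question of Choi, Li and Zhou. We do not know whether (2) always holds. Even when it does, one would still have to produce a klt complement on the generic fiber.

Finally, hypothesis (b) of Theorem \ref{th:main} cannot be dropped, even for smooth rational surfaces. Let $X$ be the blow-up of $\bP^2$ at nine distinct points of a smooth cubic, and let $A$ be ample. For $\tau>0$, the divisor $N_\tau=-K_X+\tau A$ is ample and satisfies (a) with $\Delta=0$. Rational curves through a very general point are free, so $\ell(N_\tau)\ge2$. On the other hand, $N_\tau^2\to0$ as $\tau\to0$, so by Lemma \ref{lm:easy} no fixed multiple of $N_\tau$ stays birational.

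This surface is not of Fano type, and we know no such example that is.

\begin{question}
Is there a constant $C(n)$ such that $\ell(N)\le C(n)\,\varepsilon(N)$ for every ample $\bR$-divisor $N$ on every $n$-dimensional variety of Fano type?
\end{question}

\begin{thebibliography}{BCHM10}

\bibitem[AI20]{AI} F. Ambro and A. Ito, \emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020), 107045.

\bibitem[Bir19]{Bir19} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. (2) \textbf{190} (2019), 345--463.

\bibitem[Bir23]{Bir23} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{137} (2023), 47--105.

\bibitem[BCHM10]{BCHM} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BDPP13]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

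\bibitem[Bro06]{Bro} A. Broustet, \emph{Constantes de Seshadri du diviseur anticanonique des surfaces de del Pezzo}, Enseign. Math. (2) \textbf{52} (2006), 231--238.

\bibitem[CLZ25]{CLZ} S. R. Choi, Z. Li and C. Zhou, \emph{Variation of cones of divisors in a family of varieties -- Fano type case}, arXiv:2504.04109.

\bibitem[HMX14]{HMX} C. D. Hacon, J. McKernan and C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. (2) \textbf{180} (2014), 523--571.

\bibitem[Khi48]{Khi} A. Ya. Khinchin, \emph{A quantitative formulation of Kronecker's theory of approximation}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{12} (1948), 113--122.

\bibitem[Kim25]{Kim} D. Kim, \emph{On volumes and the generic invariance of Fano type varieties}, preprint, 2025.

\bibitem[Kol96]{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KM98]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

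\bibitem[MM86]{MM} Y. Miyaoka and S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. (2) \textbf{124} (1986), 65--69.

\end{thebibliography}

\end{document}
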